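\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\TV}{{\rm TV}}

\begin{document}

\title[Tunneling of a crystal in three dimensions]{Tunneling of a crystal under the Kawasaki dynamics at fixed temperature in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Metastability, tunneling, Kawasaki dynamics, Wulff crystal, rigid interfaces}

\begin{abstract}
Particles on the three-dimensional torus of side $L$ evolve by the Kawasaki dynamics at a fixed low temperature, at a density for which they condense into one Wulff crystal. We prove that the time this crystal needs to move is $\exp\{\Theta(L)\}$. More precisely, start from equilibrium. Up to time $e^{cL}$ none of the six faces of the crystal is displaced, even by one lattice unit. After time $e^{CL}$, conditionally on the initial configuration, the position of the crystal is asymptotically uniform on the torus in total variation.
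\end{abstract}

\maketitle

\section{Introduction}

Beltr\'an and Landim \cite{bl1} devised a method to reduce a Markov chain with deep valleys to a simpler chain. In \cite{bl2} they applied it to the Kawasaki dynamics on a fixed two-dimensional torus: as $\beta\uparrow\infty$, a square droplet jumps among its translates at times of order $e^{2\beta}$. Gois and Landim \cite{gl} let the droplet and the torus grow slowly with $\beta$ and obtained a Brownian motion, and Kim \cite{k} treated strips. These works rest on a detailed description of the low-energy configurations. Gois and Landim observe that this description is much harder in dimension three, and leave that case open. At a fixed temperature no such description is available in any dimension.

The purpose of this article is to find the time scale of the motion of the droplet in dimension three, at a fixed low temperature and in the thermodynamic limit. The droplet is then a macroscopic Wulff crystal \cite{b,cp,biv}. We show that its valleys are indexed by the integer positions of its six faces. The time needed to leave a valley and the time needed to forget the initial position are both $\exp\{\Theta(L)\}$.

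The mechanism is classical in the physics literature. A flat face advances or recedes only through the nucleation of a monolayer \cite{bcf}, and Mullins and Rohrer \cite{mr} argued that this creates a barrier, growing with the size of a faceted crystal, against changes at constant volume. There is no such barrier in the plane, where the droplet is expected to move on a polynomial time scale \cite{fmm}. The exponential relaxation time found by Cancrini, Cesi and Martinelli \cite{ccm} in two dimensions is due to the free boundary, which holds the droplet in a corner. For the crystal on the three-dimensional torus we know of no earlier superpolynomial lower bound, and the usual path method gives only the upper bound $\exp\{O(L^2)\}$.

The three-dimensional Kawasaki dynamics has been studied before in the limit $\beta\uparrow\infty$, in connection with nucleation \cite{hnos}. At a fixed temperature, Dobrushin \cite{d} proved that an interface imposed by flat boundary conditions is rigid. Microscopic facets under a volume constraint were studied for solid-on-solid models by Bodineau, Schonmann and Shlosman \cite{bss} and by Ioffe and Shlosman \cite{is}. The difficulty stressed in \cite{bss} is the lack of control on the curved part of the crystal, where the steps interact strongly. Our arguments never describe this part. It enters only through a bound on its area in each cube.

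We borrow several tools: Ginibre's bound on the compressibility \cite{gi}, reflection positivity \cite{fils}, the exchange of clusters between two samples \cite{bm,s}, the encoding of paths by a second configuration \cite{js}, and the differential inequality behind De Giorgi's density estimates. Separate estimates for the interface and for the bulk given the interface are also used by Ganguly and Gheissari \cite{gg} for the planar Glauber dynamics.

\section{Notation and Results}

Let $\Lambda_L=(\bb Z/L\bb Z)^3$ and $\Omega_L=\{0,1\}^{\Lambda_L}$. Write $\eta(X)=\sum_{x\in X}\eta(x)$, $N(\eta)=\eta(\Lambda_L)$ and $\Omega_{L,K}=\{\eta:N(\eta)=K\}$. The Hamiltonian is $\bb H(\eta)=-\sum\eta(x)\eta(y)$, where the sum runs over the nearest-neighbor bonds. The Kawasaki dynamics $\eta_t$ exchanges the occupations of the endpoints of a bond $\{x,y\}$ at rate
\[
c_{x,y}(\eta)=\exp\{-\beta[\bb H(\sigma^{x,y}\eta)-\bb H(\eta)]_+\}\in[e^{-5\beta},1],
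\]
where $\sigma^{x,y}\eta$ is the configuration after the exchange.

Let $\partial\eta$ be the set of plaquettes dual to the bonds $\{x,y\}$ with $\eta(x)\ne\eta(y)$, and set
\[
J=\beta/2,\qquad w(\eta)=e^{-J|\partial\eta|},\qquad Z_K=\sum_{\eta\in\Omega_{L,K}}w(\eta).
\]
The dynamics is reversible for the canonical measure $\mu_K=w/Z_K$ on $\Omega_{L,K}$. Denote by $P_t$ its transition kernel, by $\mb P$ and $\mb E$ the law of the stationary process and its expectation, and by $\tau_y$ the translation by $y$.

Without the constraint on $N$, the weight $w$ defines the Ising model with zero field. For large $\beta$ its pure phases have densities $\rho_\beta=O(e^{-6J})$ and $1-\rho_\beta$, and $N/L^3$ concentrates on these two values. We use the Wulff theorem \cite{b,cp,biv} in its canonical form on the torus; see \cite[Section 1]{bss}. A box is a product of three arcs of $\bb Z/L\bb Z$.

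\smallskip\noindent{\bf (W)} {\it For large $\beta$ there are $\rho^*_\beta>\rho_\beta$ and a convex body with the symmetries of the lattice which satisfy the following. Let $\rho\in(\rho_\beta,\rho^*_\beta)$, and let $W_\rho$ be the dilate of this body with volume $(\rho-\rho_\beta)/(1-2\rho_\beta)$. If $K/L^3\to\rho$ and $\epsilon>0$, then with $\mu_K$-probability tending to $1$ there is a translate $\mc W$ of $LW_\rho$ such that}
\[
\big|\,\eta(B)-\rho_\beta|B|-(1-2\rho_\beta)|B\cap\mc W|\,\big|\le\epsilon L^3\quad\text{\it for all boxes }B.
\]

We call $\mc W$ the crystal. Decreasing $\rho_\beta^*$, we assume that $\rho^*_\beta\le1/20$ and that the width $\mf a$ of $W_\rho$ in the coordinate directions is less than $1/2$. From now on $\beta$ is larger than an absolute constant, $\rho\in(\rho_\beta,\rho_\beta^*)$ is fixed, and $K/L^3\to\rho$. All limits are taken as $L\uparrow\infty$.

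\begin{theorem}\label{t1}
There exist constants $0<c<C<\infty$, depending only on $\beta$ and $\rho$, such that
\begin{gather}
\inf_{t\le e^{cL}}\ E_{\mu_K}\Big[\min_{y\ne0}\|P_t(\eta,\cdot)-P_t(\tau_y\eta,\cdot)\|_{\TV}\Big]\longrightarrow1,\label{short}\\
\sup_{t\ge e^{CL}}\ E_{\mu_K}\Big[\max_{y}\|P_t(\eta,\cdot)-P_t(\tau_y\eta,\cdot)\|_{\TV}\Big]\longrightarrow0.\label{long}
\end{gather}
\end{theorem}

Thus up to time $e^{cL}$ the process remembers its initial position to the last lattice unit, while after time $e^{CL}$ its law is almost translation invariant.

To describe the valleys, let $\ell=\lceil(\log L)^3\rceil$ and $\theta=1/10$. For $A\subset\Lambda_L$ define
\[
V_A(\eta)=\max\big\{[\eta(X\cap A)-\theta|X|]_+\,:\,X\subset\Lambda_L\text{ connected},\ |X|\ge\ell\big\}.
\]
This quantity increases with $A$. It changes by at most $1$ when a particle is added, removed or moved. We say that $\eta$ is \emph{dilute} in $A$ if $V_A(\eta)=0$. In this case $A$ contains no connected set of $\ell$ particles.

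Consider the boxes $Q=I_1\times I_2\times I_3$ with $\mf aL/2\le|I_i|<L/2$, and let $S_i(Q)=\{x:x_i\notin I_i\}$. Let $s>0$ be the constant of Lemma \ref{gap}. Denote by $\mc E_Q$ the set of configurations $\eta\in\Omega_{L,K}$ such that
\begin{itemize}
\item $\eta$ is dilute in $S_i(Q)$ for $i=1,2,3$;
\item $V_P(\eta)\ge sL^2$ for each of the six lattice planes $P$ which contain a face of $Q$.
\end{itemize}
In words, there is only vapor outside $Q$, and a macroscopic layer rests on each face of $Q$. We call $Q$ the \emph{hull} of $\eta$. Let $\mc E=\bigcup_Q\mc E_Q$, and let $H$ be the first time at which the process has a hull different from that of $\eta_0$.

\begin{theorem}\label{t2}
The sets $\mc E_Q$ are disjoint and $\mu_K(\mc E)\to1$. With probability tending to $1$, the faces of the hull are within $o(L)$ of those of the smallest box which contains the crystal. Moreover,
\[
\mb P\big[\,e^{cL}\le H\le e^{CL}\,\big]\longrightarrow1.
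\]
For $t\ge e^{CL}$, the total variation distance between the conditional law, given $\eta_0$, of the first corner of the hull of $\eta_t$ and the uniform law on $\Lambda_L$ tends to $0$ in probability.
\end{theorem}

\begin{corollary}\label{cor}
Let $\mf C(t)=\mb E[\eta_0(0)\eta_t(0)]-(K/L^3)^2$. Then
\[
\liminf_{L\to\infty}\ \inf_{t\le e^{cL}}\mf C(t)\ge(\rho-\rho_\beta)(1-\rho_\beta-\rho)>0,\qquad\lim_{L\to\infty}\ \sup_{t\ge e^{CL}}|\mf C(t)|=0.
\]
\end{corollary}

\begin{remark}
We do not show that $L^{-1}\log H$ converges, and we do not identify the motion between the times $e^{cL}$ and $e^{CL}$. By analogy with \cite{gl} one expects a Brownian limit. The definition of $\mc E_Q$ contains only as much flatness as the dynamics requires. The questions of \cite{bss} on the size and shape of the facets are not addressed here.
\end{remark}

Below, $C_0$ denotes absolute constants, while $c$ and $C$ may depend on $\beta$ and $\rho$. All of them may change from line to line, and $L$ is large. We write $\epsilon_L$ for quantities which vanish faster than any power of $L$. An event holds with \emph{overwhelming probability} if its complement has probability at most $\epsilon_L$. Distances are in the sup norm, and $B_r(x)$ is the cube of radius $r$ around $x$. Two plaquettes \emph{touch} if they share a point. The \emph{contours} of $\eta$ are the components of $\partial\eta$ for this relation.

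Section \ref{sketch} outlines the argument. In Section \ref{chem} we bound the chemical potential, and in Section \ref{flat} we compare the crystal with a flat interface. The lower bounds on the time scale are proved in Section \ref{valleys}, and the upper bounds in Section \ref{move}. Two counting lemmas are postponed to Section \ref{general}.

\section{Sketch of the proof}\label{sketch}

A monolayer of area $v$ on a face costs a step energy of order $\sqrt v$. If the chemical potential is of order $1/L$, it gains at most $O(v/L)$. The cost wins until $v$ is of order $L^2$, which produces a barrier of order $L$.

We first show that $\log Z_K$ is indeed $O(1/L)$-Lipschitz in $K$. This replaces the constraint $N=K$ by an $O(1/L)$-Lipschitz potential.

We then study all measures with such a potential at once. A sample $\eta$ is compared with an independent sample $\xi$ of the Dobrushin state. A cluster on which $\eta>\xi$ can be transferred from $\eta$ to $\xi$, where its cost is known. It follows that, for a slab $S$, either $V_S=0$ or $V_S\ge sL^2$, with overwhelming probability. The measure tilted by $e^{V_S/L}$ belongs to the same class. This turns the dichotomy into a bottleneck of probability $e^{-cL}$.

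For the upper bound we translate the configuration by one unit, a small piece at a time. Translating all the particles in a region would create a seam of area $L^2$. We therefore translate only the large contours, and keep the small ones in equilibrium around them. The seam is then the intersection of the surface of the crystal with the boundary of the region. The regions can be chosen so that it always has length $O(L)$.

\section{The chemical potential}\label{chem}

\begin{proposition}\label{lip}
There exists $\lambda_0<\infty$ such that $Z_{k}\le Z_K\,e^{\lambda_0|k-K|/L}$ for all $0\le k\le L^3$.
\end{proposition}

Let $f(k)=\log Z_k$. Fix $c_1>0$ such that $\rho_\beta\le\rho-4c_1$ and $\rho+2c_1<\rho^*_\beta$.

\begin{lemma}\label{three}
Uniformly over $|k/L^3-\rho|\le2c_1$, the following hold.
\begin{enumerate}
\item $f(k')\le f(k)+CL^2$ for all $k'$.
\item $f(k+1)-2f(k)+f(k-1)\ge-C/L^3$.
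\item Every closed interval of length $2L^2$ in $[0,c_1L^3]$ contains an integer $u$ such that $f(k+u)+f(k-u)\ge2f(k)-8\log L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The configurations with $N\le k$ carry at least a third of the total weight $\sum_{k'}Z_{k'}$. Flip the sites of such a configuration one by one, in lexicographic order. At some step the number of particles equals $k$, and at every step $|\partial\eta|$ has changed by at most $3L^2$. Hence $\sum_{k'}Z_{k'}\le3(L^3+1)e^{3JL^2}Z_k$.

(2) This is Ginibre's argument. For a vacant site $x$, let $y_x\in[e^{-6J},e^{6J}]$ be the factor by which $w$ changes when $x$ is filled, and let $Y=\sum_xy_x$. Filling two vacant sites $x\neq x'$ multiplies $w$ by at least $y_xy_{x'}$. With $E$ the expectation under $\mu_{k-1}$, we get
\[
kZ_k=Z_{k-1}E[Y],\qquad k(k+1)Z_{k+1}\ge Z_{k-1}\big(E[Y]^2-e^{6J}E[Y]\big).
\]
Since $k$ and $E[Y]$ are at least $cL^3$, it follows that $Z_{k+1}Z_{k-1}\ge(1-C/L^3)Z_k^2$.

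(3) Let $T^+=\{0<x_1<L/2\}$, let $T^-$ be its image under $x_1\mapsto-x_1$, and let $U=\eta(T^+)-\eta(T^-)$. Fix the configuration on the planes preserved by the reflection. The total weight of the configurations with $m$ particles in $T^+$ and $m'$ in $T^-$ is a positive semidefinite matrix in $(m,m')$. Indeed, for even $L$ it has rank at most one. For odd $L$ the two halves interact only through bonds between mirror sites, and the kernel $e^{-J\mb 1\{a\ne b\}}$ is positive definite. The Cauchy--Schwarz inequality, applied to this matrix and then to the sum over the fixed planes, gives
\begin{equation}\label{rp}
Z_k\,\mu_k[U=u]\le\sqrt{Z_{k+u}Z_{k-u}}\,.
\end{equation}

The sequence $U(\tau_{je_1}\eta)$, $j\in\bb Z/L\bb Z$, has increments bounded by $2L^2$. The crystal fits in half of the torus. By (W), with probability at least $1/2$ the sequence takes a value above $c_1L^3$ and a negative value, and so it visits the given interval. By translation invariance, some $u$ in the interval satisfies $\mu_k[U=u]\ge L^{-4}$. Insert this in \eqref{rp}.
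\end{proof}

\begin{proof}[Proof of Proposition \ref{lip}]
By (1), it is enough to show that $|f(k_0+1)-f(k_0)|\le C/L$ whenever $|k_0/L^3-\rho|\le c_1$. Suppose that $f(k_0+1)-f(k_0)=h/L$ with $h$ large and positive. The negative case is the mirror image of this one.

Let $d=2L^2$. By (2), all the increments of $f$ on $[k_0,k_0+2d]$ are at least $h/2L$. Put $F=f(k_0+d)$ and $k_1=k_0+2d$. Then $f\le F$ on $[k_0,k_0+d]$, and $f(k_1)-F\ge hL$.

Given $k_n$, use (3) at $k_n$ to find $u$ with $k_n-u\in[k_0,k_0+d]$, and set $k_{n+1}=k_n+u$. Then
\[
k_{n+1}-k_0\le2(k_n-k_0),\qquad f(k_{n+1})-F\ge2[f(k_n)-F]-8\log L.
\]
Since $k_n-k_0\le2^nd$, we can continue as long as $2^nd\le c_1L^3$. For the last such $n$ we have $2^n\ge c_1L/4$, and therefore
\[
f(k_n)-F\ge2^{n-1}(hL-8\log L)\ge(c_1L/8)(hL-8\log L).
\]
By (1), $h\le C$.
\end{proof}

Call a probability measure on $\Omega_L$ \emph{$\lambda$-Lipschitz} if it is proportional to $w\,e^{\Psi}$, where $\Psi$ changes by at most $\lambda/L$ when one site is flipped. Let $\nu_0$ be the $\lambda_0$-Lipschitz measure with $\Psi=-\lambda_0|N-K|/L$. By Proposition \ref{lip} its normalizing constant is at most $(L^3+1)Z_K$. Hence
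\begin{equation}\label{dom}
\mu_K\le2L^3\,\nu_0 .
\end{equation}

\section{Comparison with a flat interface}\label{flat}

\subsection{Two reference measures}
We use two Ising measures on $\bb Z^3$ with weight $e^{-J|\partial\xi|}$. The measure $\pi_2$ lives in a large cylinder $[-m,m]^2\times\bb Z$, with boundary condition $\zeta(x)=\mb 1\{x_3\le0\}$. The measure $\pi_3$ lives in a large cube, with boundary condition $\zeta\equiv0$. In both cases a \emph{defect} is a site where $\xi\ne\zeta$. For $D\in\{2,3\}$ put $\alpha=(D-1)/D$, and let $\delta=\theta/3$.

We recall Dobrushin's results \cite[Lemmas 8 and 9]{d}; see also \cite[Section 2]{ghl}. Under $\pi_2$ there is one infinite contour, the interface. Its vertical plaquettes are distributed among its \emph{walls}, and two vertical plaquettes which touch belong to the same wall. The interface is encoded by the collection of its \emph{groups of walls}, each wall being recorded up to a vertical translation. A group $F$ has an excess area $\mf m(F)$, which is at least half its number of plaquettes. For large $J$, uniformly in the cylinder:
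\begin{itemize}
\item at most $C_0^k$ groups of excess area $k$ have a horizontal projection which meets a given unit square;
\item deleting a group $F$ from the collection gives the collection of another interface, whose probability is larger by a factor at least $e^{(J-C_0)\mf m(F)}$.
\end{itemize}
By iteration, given distinct groups $F_1,\dots,F_j$ are all present with probability at most $\prod_ie^{-(J-C_0)\mf m(F_i)}$. By the Peierls argument, under both measures, given finite contours $\gamma_1,\dots,\gamma_j$ are all present with probability at most $\prod_ie^{-J|\gamma_i|}$.

\begin{lemma}\label{rigid}
For $D\in\{2,3\}$, $x\in\bb Z^3$ and $n\ge1$, the $\pi_D$-probability that some connected set $X\ni x$ with $n$ sites contains at least $\delta n$ defects is at most $C_0e^{-n^\alpha}$.
\end{lemma}

\begin{proof}
Under $\pi_3$ every defect lies in the interior of a contour $\gamma$, and this interior has at most $|\gamma|^{3/2}$ sites. Apply Lemma \ref{animals} to the contours, with their interiors as supports.

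Under $\pi_2$ the configuration $\zeta$ is constant on each horizontal plane. Hence every defect is enclosed, in its plane, by a circuit of vertical plaquettes of $\partial\xi$. This circuit belongs to a single finite contour or to a single wall. By planar isoperimetry, the horizontal circuits of a contour $\gamma$ enclose at most $|\gamma|^2$ sites in all, and those of a group $F$ at most $\mf m(F)^2$ sites.

At least $\delta n/2$ defects of $X$ are of one of these two kinds. For the contours, apply Lemma \ref{animals} in $\bb Z^3$, the support being the set of enclosed sites. For the groups, apply it in $\bb Z^2$ to the projection of $X$, with size $\mf m(F)$, the support being the projection of the set of enclosed sites.
\end{proof}

\subsection{A dichotomy}
Let $\kappa=1/(24J)$. Fix $\lambda\ge1$ and $0<r\le\min\{1/(4\lambda),1/10\}$, and put $R=\lfloor rL\rfloor$. Fix $x_0\in\Lambda_L$ and $D\in\{2,3\}$. Identify $B=B_{2R}(x_0)$, by any lattice isometry, with a cube inside the domain of $\pi_D$. Let $A=\{x\in B:\zeta(x)=0\}$.

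\begin{proposition}\label{dich}
Uniformly over the $\lambda$-Lipschitz measures $\nu$, with overwhelming $\nu$-probability one of the following holds.
\begin{enumerate}
\item Every connected set $X\ni x_0$ with $\ell\le|X|\le6\ell$ satisfies $\eta(X\cap A)\le\theta|X|$.
\item There is a connected set $\mc C\subset B$ of occupied sites with $|\mc C|\ge(\kappa R/4)^D$ and $|\mc C\cap A|\ge(1-\delta)|\mc C|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\eta\sim\nu$ and $\xi\sim\pi_D$ be independent. Call $\xi$ \emph{regular} if every connected $X\subset B$ with $|X|\ge\ell$ contains fewer than $\delta|X|$ defects. By Lemma \ref{rigid}, $\xi$ is regular with overwhelming probability.

Let $\Delta=\{x\in B:\eta(x)\ne\xi(x)\}$. A site of $\Delta$ is positive if $\eta>\xi$ there, and negative otherwise. Open each bond joining two sites of the same sign independently with probability $p=1-e^{-2J}$. Let $\omega$ be the set of open bonds; its components in $\Delta$ are called clusters. To \emph{swap} a subset of $\Delta$ is to exchange the values of $\eta$ and $\xi$ on it.

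A bond inside $\Delta$ contributes $0$ to $|\partial\eta|+|\partial\xi|$ if its endpoints have the same sign, and $2$ otherwise. The contribution of any other bond of $B$ is not affected by swaps. Hence the probability of a triple $(\eta,\xi,\omega)$, in which open bonds join equal signs, is
\begin{equation}\label{es}
\Theta(\eta,\xi)\;e^{\Psi(\eta)}\,\Big(\frac p{1-p}\Big)^{|\omega|},
\end{equation}
where $\Theta$ is invariant under swaps in the interior of $B$.

\smallskip\noindent\emph{Step 1: large clusters.}
Fix a site $x\in B_{6\ell}(x_0)$. If $x$ is positive, let $\mc C_j$, $j\le R$, be the set of sites joined to $x$ by open paths inside $B_j(x)$. Let $m_j=|\mc C_j|$, and let $t_j$ be the number of sites of $\mc C_j$ at distance exactly $j$ from $x$. For $j\le R$ and $\ell\le n\le R^D$, we claim that
\begin{equation}\label{cut}
P\big[\,x\text{ positive},\ \xi\text{ regular},\ m_j=n,\ t_j\le\kappa n^\alpha\,\big]\le C_0\,e^{-n^\alpha/2}.
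\end{equation}

On this event, close the open bonds which leave $\mc C_j$ and swap $\mc C_j$. Call $(\eta',\xi',\omega')$ the result. The set $\mc C_j$ is the cluster of $x$ in $\omega'$. A preimage is therefore determined by a subset of the at most $3t_j$ bonds which join $\mc C_j$ to the complement of $B_j(x)$. By \eqref{es}, the total probability of the preimages is at most that of the image multiplied by
\[
e^{\lambda n/L}(1-p)^{-3\kappa n^\alpha}\le e^{n^\alpha/4}\,e^{6J\kappa n^\alpha}=e^{n^\alpha/2}.
\]
We used here that $n=n^\alpha n^{1/D}\le n^\alpha R$.

Since $\xi$ is regular and vanishes on $\mc C_j$, at least $(1-\delta)n$ sites of $\mc C_j$ belong to $A$. These sites are defects of $\xi'$. By Lemma \ref{rigid} the images have total probability at most $C_0e^{-n^\alpha}$, which proves \eqref{cut}.

As $\ell^\alpha\ge(\log L)^{3/2}$, with overwhelming probability $\xi$ is regular and none of the events in \eqref{cut} occurs, for any $x$, $j$, $n$. Assume this, and suppose that a positive site $x\in B_{6\ell}(x_0)$ has a cluster with at least $\ell$ sites. Then $m_\ell\ge\ell$. If $m_R<(\kappa R/4)^D$, then for all $\ell<j\le R$,
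\[
m_j-m_{j-1}\ge t_j>\kappa m_j^\alpha,\qquad\text{and so}\qquad m_j^{1/D}-m_{j-1}^{1/D}\ge\kappa/D .
\]
Summing over $j$ gives $m_R\ge(\kappa R/4)^D$, a contradiction. Thus (2) holds with $\mc C=\mc C_R$, the bound on $|\mc C\cap A|$ coming from the regularity of $\xi$.

\smallskip\noindent\emph{Step 2: small clusters.}
Let $\Delta_0$ be the union of the clusters with fewer than $\ell$ sites. Let $\mc F$ be the event that some connected $X\ni x_0$ with $\ell\le|X|\le6\ell$ satisfies $|X\cap\Delta_0\cap A|\ge2\delta|X|$. This event depends only on $(\Delta,\omega)$. On $\mc F$, take the first such $X$ in a fixed order and swap all the clusters of $\Delta_0$ which meet it.

This map is an involution of $\mc F$. By \eqref{es} it changes probabilities by a factor at most $e^{6\lambda\ell^2/L}\le2$. In one of the two triples which it pairs, $\xi$ occupies at least half of $X\cap\Delta_0\cap A$, and so is not regular. Hence $P[\mc F]\le\epsilon_L$.

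Suppose finally that $\xi$ is regular, that $\mc F$ fails, and that all the positive sites of $B_{6\ell}(x_0)$ lie in $\Delta_0$. For $X$ as in (1),
\[
\eta(X\cap A)\le\xi(X\cap A)+|X\cap\Delta_0\cap A|\le3\delta|X|=\theta|X|.\qedhere
\]
\end{proof}

\section{The valleys}\label{valleys}

Every connected set with at least $\ell$ sites can be partitioned into connected sets with between $\ell$ and $6\ell$ sites. To see this, root a spanning tree at a leaf and repeatedly cut off a minimal subtree with at least $\ell$ sites. Such a subtree has at most $5\ell$ sites, and the final remainder is attached to an adjacent piece. Consequently,
\begin{equation}\label{witness}
V_A(\eta)>0\ \Longrightarrow\ \eta(X\cap A)>\theta|X|\text{ for a connected $X$ with }\ell\le|X|\le6\ell .
\end{equation}

A \emph{slab} is a set $\{x:x_i\in I\}$, where the arc $I$ and its complement both have at least $\mf aL/3$ points. There are at most $3L^2$ slabs. Put $\lambda=\lambda_0+1$.

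\begin{lemma}\label{gap}
There exists $s>0$ such that the following holds with overwhelming probability, uniformly over the $\lambda$-Lipschitz measures. For every slab $S$, either $V_S=0$, or there is a connected set $\mc C$ of at least $2sL^2$ particles with $|\mc C\cap S|\ge(1-\delta)|\mc C|$. In the second case $V_S\ge sL^2$.
\end{lemma}

\begin{proof}
Let $r=\min\{1/(4\lambda),\mf a/15\}$ and $s=(\kappa r)^2/40$. For every $x_0$, the slab meets $B_{2R}(x_0)$ along a half-space. Apply Proposition \ref{dich} with $D=2$ and $A=S\cap B_{2R}(x_0)$, for all $x_0$ and $S$, and use \eqref{witness}. In the second case $V_S\ge(1-\delta-\theta)|\mc C|\ge sL^2$.
\end{proof}

\begin{proposition}\label{bottle}
For every slab $S$,
\[
\mu_K\big[\,sL^2/4\le V_S\le3sL^2/4\,\big]\le4L^3e^{-sL/4}.
\]
\end{proposition}

\begin{proof}
Let $\psi=[\,sL^2/2-|V_S-sL^2/2|\,]_+$. This function is positive only if $0<V_S<sL^2$, and it changes by at most $1$ when a site is flipped. The probability measure $\nu$ proportional to $e^{\psi/L}\nu_0$ is therefore $\lambda$-Lipschitz. By Lemma \ref{gap}, $\nu[\psi=0]\ge1/2$. This means that
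\[
E_{\nu_0}[e^{\psi/L}]\le2\,\nu_0[\psi=0]\le2 .
\]
On the event considered, $\psi\ge sL^2/4$. Conclude by Markov's inequality and \eqref{dom}.
\end{proof}

\begin{lemma}\label{hull}
Fix a small $\epsilon>0$. With $\mu_K$-probability tending to $1$, $\eta$ has a hull whose faces are within $2\epsilon L$ of those of the smallest box containing $\mc W$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{dich} to $\nu_0$, with $D=3$ and $r=\min\{1/(4\lambda),\epsilon/3\}$. By \eqref{dom}, the conclusion holds under $\mu_K$ for all $x_0$ at once. If $x_0$ is at distance more than $\epsilon L$ from $\mc W$, then (W) gives
\[
\eta(B_{2R}(x_0))\le2\rho_\beta(4R+1)^3<(\kappa R/4)^3,
\]
because $\rho_\beta=O(e^{-6J})$ and $\beta$ is large. The second alternative is thus excluded at these points. By \eqref{witness}, $\eta$ is dilute outside the $\epsilon L$-neighborhood of $\mc W$.

Let $I_i$ be a minimal arc, inside the $i$-th projection of this neighborhood, such that $\eta$ is dilute in $S_i=\{x_i\notin I_i\}$. By (W), $\eta$ is not dilute in a set which contains a cube of macroscopic size inside $\mc W$. So the endpoints of $I_i$ are within $2\epsilon L$ of those of the projection of $\mc W$.

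Let $P$ be the plane through an endpoint of $I_i$. By minimality, $V_{S_i\cup P}>0$. Lemma \ref{gap} and \eqref{dom} provide a connected set $\mc C$ of at least $2sL^2$ particles with $|\mc C\cap(S_i\cup P)|\ge(1-\delta)|\mc C|$. Since $\eta$ is dilute in $S_i$, we have $|\mc C\cap S_i|\le\theta|\mc C|$. Hence $V_P\ge(1-\delta-2\theta)|\mc C|\ge sL^2$.
\end{proof}

\begin{proof}[Proof of the lower bounds]
Say that two configurations are \emph{on the same side} if, for every slab $S$, the inequality $V_S<sL^2/2$ holds for both or for neither.

Suppose that $\eta\in\mc E_Q$ and $\eta'\in\mc E_{Q'}$ are on the same side. Then $V_{S_i(Q)}(\eta')<sL^2$. So $S_i(Q)$ contains neither of the planes through the endpoints of $I_i'$, and these endpoints belong to $I_i$. Both arcs are shorter than $L/2$, and thus $I'_i\subset I_i$. By symmetry, $Q=Q'$. In particular, the sets $\mc E_Q$ are disjoint.

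Let $\mc B$ be the union over all slabs of the events in Proposition \ref{bottle}. The process is stationary and its total jump rate is at most $3L^3$. It therefore visits $\mc B$ before time $t$ with probability at most $(1+3L^3t)\mu_K(\mc B)$, which vanishes for $t=e^{sL/5}$. A jump changes each $V_S$ by at most $1$. As long as $\mc B$ is avoided, $\eta_t$ and $\eta_0$ are on the same side. Together with Lemma \ref{hull}, this proves that $\mb P[H\ge e^{cL}]\to1$ with $c=s/5$.

By stationarity, $\mb P[\eta_t\in\mc E]\to1$. Hence, if $Q$ is the hull of $\eta$, then $P_t(\eta,\mc E_Q)\to1$ in mean, uniformly in $t\le e^{cL}$. For $y\ne0$, the measure $P_t(\tau_y\eta,\cdot)$ gives this same mass to the disjoint set $\mc E_{Q+y}$. This proves \eqref{short}.
\end{proof}

\section{Tunneling among the valleys}\label{move}

Throughout this section $G$ is a function from $\Omega_{L,K}$ to the unit ball of a Hilbert space, and
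\[
\mc D(G)=\frac12\sum_{\{x,y\}}\sum_\eta\mu_K(\eta)\,c_{x,y}(\eta)\,\|G(\sigma^{x,y}\eta)-G(\eta)\|^2 .
\]

\begin{proposition}\label{transl}
For every unit lattice vector $e$, uniformly in $G$,
\[
E_{\mu_K}\|G(\tau_e\eta)-G(\eta)\|\le e^{CL}\,\mc D(G)^{1/2}+\epsilon_L .
\]
\end{proposition}

\subsection{Paths which do not conserve particles}
We first extend $G$ to $\Omega_L$. Let $\mc I$ be the set of sites whose three coordinates belong to $\{0,2,\dots,2\lfloor L/2\rfloor-2\}$. A site of $\mc I$ is \emph{free} for $\xi$ if its six neighbors are vacant. Flipping free sites does not change the set of free sites.

Order $\mc I$ uniformly at random. If $N(\xi)=K-v$ with $v\ge0$, let $\hat\xi$ be obtained by filling the first $v$ vacant free sites. If $N(\xi)=K+v$, empty the first $v$ occupied ones. When this is impossible, let $\hat\xi$ be a fixed element of $\Omega_{L,K}$. Set $\hat G(\xi)=E[G(\hat\xi)]$. This function coincides with $G$ on $\Omega_{L,K}$.

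\begin{lemma}\label{step}
For every $C_1$ there exists $C_2$ with the following property. Let $\xi,\xi'$ be random configurations. Let $\mc G$ be an event on which $|N(\xi)-K|\le C_1L^2$ and $\xi,\xi'$ differ in at most $\sqrt L$ sites. Assume that
\begin{equation}\label{dens}
P[\mc G,\ \xi=\eta]\le e^{C_1L}\,w(\eta)/Z_K\quad\text{for all }\eta\in\Omega_L .
\end{equation}
Then $E\big[\,\|\hat G(\xi)-\hat G(\xi')\|\,\mb 1_{\mc G}\big]\le e^{C_2L}\,\mc D(G)^{1/2}+2e^{-L}$.
\end{lemma}

\begin{proof}
A particle is adjacent to at most two sites of $\mc I$, and $\rho\le1/20$. So on $\mc G$ the number $M$ of free sites is at least $L^3/50$. Fix the set of free sites and the configuration elsewhere. The total weight of the configurations with $m$ occupied free sites is proportional to $b(m)=\binom Mmz^m$, where $z=e^{-6J}$. Let $\bar m=Mz/(1+z)$.

If $|m-\bar m|\ge u\ge1$, moving $m$ by one unit towards $\bar m$ multiplies $b(m)$ by at least $1+u/L^3$. Call $\xi$ \emph{unbalanced} if $|m-\bar m|>C_3L^2$. Moving $m$ by $L^2$ units, we see that the unbalanced configurations with $|N-K|\le C_1L^2$ have total weight at most
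\[
2e^{-(C_3-1)L/2}\sum_{|k-K|\le(C_1+1)L^2}Z_k .
\]
For $C_3$ large this is at most $e^{-(C_1+1)L}Z_K$, by Proposition \ref{lip}. By \eqref{dens}, the unbalanced configurations contribute at most $2e^{-L}$ to the expectation.

If $\xi$ is balanced and $\hat\xi$ has $\hat m$ occupied free sites, then $|\hat m-m|\le C_1L^2$. In this range $|\log b(j+1)-\log b(j)|\le C/L$, so that $b(m)\le e^{CL}b(\hat m)$. The map $\xi\mapsto\hat\xi$ sends the uniform law on $m$-subsets of the free sites to the uniform law on $\hat m$-subsets. Summing \eqref{dens} over $m$ gives
\[
P[\mc G,\ \xi\text{ balanced},\ \hat\xi=\eta]\le e^{CL}\mu_K(\eta).
\]

Use the same order on $\mc I$ for $\xi$ and $\xi'$. Then $\hat\xi$ and $\hat\xi'$ differ in at most $C_0\sqrt L$ sites. So $\hat\xi'=\varsigma\hat\xi$, where $\varsigma$ is a product of at most $C_0\sqrt L$ transpositions of sites. There are $e^{o(L)}$ such products. It remains to check, for each fixed $\varsigma$, that
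\[
E_{\mu_K}\|G(\varsigma\eta)-G(\eta)\|\le e^{CL}\,\mc D(G)^{1/2}.
\]
Write each transposition as a product of at most $3L$ nearest-neighbor exchanges along a shortest path. Every partial product is a permutation which moves at most $C_0L$ sites, and so it changes $\mu_K$ by a factor at most $e^{CL}$. As the rates are bounded below, the triangle and Cauchy--Schwarz inequalities give the bound.
\end{proof}

\subsection{Large and small contours}
A contour is \emph{small} if it has fewer than $L^{3/2}$ plaquettes, and \emph{large} otherwise. Every elementary square of the lattice crosses a contour an even number of times. Hence the $L^2$ closed straight lines in a given direction all cross it with the same parity, and for a small contour this parity is even. A small contour $\gamma$ therefore bounds a set of sites. Its smaller side, the interior, has at most $C_0|\gamma|^{3/2}$ sites.

Flipping the interiors of all the small contours of $\eta$ gives a configuration $\bar\eta$, the \emph{profile} of $\eta$. The set $\partial\bar\eta$ is the union of the large contours of $\eta$.

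For an arbitrary $\phi\in\Omega_L$, consider the families $\mc S$ of small contours which touch neither one another nor $\partial\phi$. Let $\phi\oplus\mc S$ be obtained from $\phi$ by flipping their interiors. Define
\[
Z(\phi)=\sum_{\mc S}w(\phi\oplus\mc S)=w(\phi)\sum_{\mc S}\prod_{\gamma\in\mc S}e^{-J|\gamma|}.
\]
Let $\mf g_\phi$ be the law of $\phi\oplus\mc S$ when $\mc S$ is chosen with these weights. If $\phi$ has only large contours, then the configurations $\phi\oplus\mc S$ are exactly those with profile $\phi$. In particular,
\begin{equation}\label{prof}
\mu_K[\bar\eta=\phi]\le Z(\phi)/Z_K .
\end{equation}

By the cluster expansion \cite{kp}, $\log[Z(\phi)/w(\phi)]$ is the sum of weights $\Phi(\mathsf C)$ over the connected collections $\mathsf C$ of small contours which do not touch $\partial\phi$. These weights are translation invariant and do not depend on $\phi$. For large $J$, the sum of $|\Phi(\mathsf C)|e^{\|\mathsf C\|}$ over the collections touching a given plaquette is at most $1$, where $\|\mathsf C\|$ is the total size. Share the weight of each collection which touches $\partial\phi$ equally among the plaquettes of $\partial\phi$ it touches. This gives
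\begin{equation}\label{ce}
\log Z(\phi)={\rm const}+\sum_{p\in\partial\phi}g(p,\phi),\qquad|g|\le J+1 .
\end{equation}
Here $|g(p,\phi)-g(p',\phi')|\le C_0e^{-u}$ whenever $\partial\phi$ within distance $u$ of $p$ is a translate of $\partial\phi'$ within distance $u$ of $p'$.

\begin{lemma}\label{growth}
With overwhelming $\mu_K$-probability,
\begin{equation}\label{gr}
\text{every cube of side $u\ge\ell$ contains at most $Cu^2$ plaquettes of }\partial\bar\eta .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dom} we may work with $\nu_0$, and by covering we may assume $u\le L/2$. Consider the plaquettes of $\partial\eta$ dual to bonds inside the cube, and their components. Let $\gamma$ be the union of the components which reach the inner boundary of the cube or have at least $\ell$ plaquettes. It contains the part of $\partial\bar\eta$ in the cube.

Each component crosses every elementary square of the cube an even number of times. So $\gamma$ is the boundary, within the cube, of a set of sites. Flipping this set erases $\gamma$, affects at most $6u^2$ other bonds, and changes $\Psi$ by at most $\lambda_0u^2$. Thus a given $\gamma$ has probability at most $e^{-J|\gamma|+Cu^2}$.

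There are at most $C_0^{k+u^2}$ possible sets $\gamma$ with $k$ plaquettes. Indeed, at most $k/\ell$ components avoid the boundary, and each of them has at most $e^\ell$ possible roots. Summing over $k\ge C'u^2$, with $C'$ large, gives a probability at most $e^{-u^2}$.
\end{proof}

\subsection{Resampling the small contours}
Let $\bar G(\phi)=E_{\mf g_\phi}[\hat G]$. Given two families $\mc S,\mc S'$ of small contours, a \emph{bunch} is a component of the set of all their plaquettes. Exchanging $\mc S$ and $\mc S'$ on a bunch $O$ modifies $\phi\oplus\mc S$ in at most $C_0|O|^{3/2}$ sites.

\begin{lemma}\label{bulk}
We have $E_{\mu_K}\|G(\eta)-\bar G(\bar\eta)\|\le e^{CL}\mc D(G)^{1/2}+\epsilon_L$. Moreover, if $\eta\sim\mu_K$ and, given $\eta$, $\eta'\sim\mf g_{\bar\eta}$, then $|N(\eta')-K|\le CL^2$ with overwhelming probability.
\end{lemma}

\begin{proof}
Write $\eta=\phi\oplus\mc S$ and $\eta'=\phi\oplus\mc S'$, with $\phi=\bar\eta$. The pair has probability
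\begin{equation}\label{pair}
\frac{w(\eta)\,w(\eta')}{Z_K\,Z(\phi)}\,\mb 1\{N(\eta)=K\}.
\end{equation}
The interior of a small contour $\gamma$ has at most $C_0L^{3/4}|\gamma|$ sites. By \eqref{dom} and the Peierls argument, the hypothesis of Lemma \ref{bunch} therefore holds. So, with overwhelming probability, all bunches have at most $\ell$ plaquettes and $\sum_O|O|^3\le4L^3$.

Enumerate the $3L^3$ plaquettes. Exchange $\mc S$ and $\mc S'$ on the bunches whose first plaquette has rank at most $k$, and call $(\xi_k,\xi_k')$ the resulting pair. Then $\xi_0=\eta$ and $\xi_{3L^3}=\eta'$, and consecutive configurations $\xi_k$ differ in at most $C_0\ell^{3/2}$ sites. The exchange is an involution which preserves $\phi$ and the product of the weights. Summing \eqref{pair} over the second configuration gives
\[
P[\xi_k=\xi]\le w(\xi)/Z_K\quad\text{for all }\xi .
\]

We now bound the number of particles. The \emph{orbit} of a pair is the set of pairs obtained from it by exchanging any set of bunches. Consider an orbit with $\sum_O|O|^3\le4L^3$. Under the uniform measure on it, the number of particles of the first configuration is a function of independent signs, one for each bunch. Let $\bar N$ be its mean, and let $v=\max_k|N(\xi_k)-\bar N|$.

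By the bounded differences inequality, the fraction of the orbit on which $v\ge u$ is at most $8L^3e^{-u^2/C_0L^3}$. Also, on at least half of the orbit the first configuration has $|N-\bar N|\le L^2$. If the orbit contains a pair with $N(\eta)=K$ and $v<u+1$, then $|\bar N-K|<u+1$. We compare the weight of such pairs with that of this half of the orbit, and sum over the orbits using \eqref{pair}:
\[
P\Big[\,u\le v<u+1,\ \sum_O|O|^3\le4L^3\Big]\le16L^3e^{-u^2/C_0L^3}\sum_{|k-K|\le u+1+L^2}\frac{Z_k}{Z_K}\,.
\]
By Proposition \ref{lip}, the sum of the right-hand side over the integers $u\ge CL^2$ is at most $e^{-L}$ when $C$ is large. Hence $\max_k|N(\xi_k)-K|\le2v\le CL^2$ with overwhelming probability.

Apply Lemma \ref{step} to each pair $(\xi_k,\xi_{k+1})$ and sum over $k$. This bounds $E\|G(\eta)-\hat G(\eta')\|$, and Jensen's inequality concludes the proof.
\end{proof}

\subsection{Translating the large contours}
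Fix a profile $\phi$ which satisfies \eqref{gr}, and let $\Gamma=\partial\phi$. For a set $Y$ of plaquettes, let
\[
\Sigma(Y)=\sum_{p\in\Gamma}e^{-{\rm dist}(p,Y)} .
\]
For a set of sites $A$, write $\partial A$ for its boundary plaquettes.

\begin{lemma}\label{sweep}
There are sets $\varnothing=A_0\subset A_1\subset\dots\subset A_{L^3}=\Lambda_L$, determined by $\phi$, with the following properties. Each $A_k$ is a union of at most $C_0\log L$ boxes, $|A_{k+1}\setminus A_k|\le\ell^3$, and $\Sigma(\partial A_k)\le CL$.
\end{lemma}

\begin{proof}
Since $|\Gamma|\le CL^2$, averaging gives three coordinate planes with $\Sigma\le CL$. They cut the torus into a cube.

Consider a box whose longest side has length $u\ge\ell$, and the cross-sections $\Pi$ orthogonal to this side in its middle third. The sum of $e^{-{\rm dist}(p,\Pi)}$ over these cross-sections is at most $C_0e^{-d/2}$, where $d$ is the distance from $p$ to the box. By \eqref{gr}, the sum of $\Sigma(\Pi)$ over them is at most $Cu^2$. So one of them has $\Sigma(\Pi)\le Cu$. Split the box along it, and continue until all the sides are shorter than $\ell$.

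We obtain a binary tree of boxes. Along each branch the longest side shrinks by a factor at most $3/4$ every three generations. Let $A_k$ be the union of the first $k$ leaves from left to right, and $A_k=\Lambda_L$ once the leaves are exhausted. Then $A_k$ is the union of the $k$-th leaf and of the left siblings of the boxes on its branch. Its boundary lies in the three initial planes and in the cuts of the ancestors of this leaf. The corresponding values of $\Sigma$ have a sum bounded by a geometric series, which is at most $CL$.
\end{proof}

Let $\phi_k$ be equal to $\tau_e\phi$ on $A_k$ and to $\phi$ elsewhere. Thus $\phi_0=\phi$ and $\phi_{L^3}=\tau_e\phi$.

\begin{lemma}\label{shear}
Let $\eta\sim\mu_K$ and $\phi=\bar\eta$. If $\phi$ satisfies \eqref{gr}, let $\xi_k\sim\mf g_{\phi_k}$. Then, for all $k$ and $\xi$,
\[
P[\,\phi\text{ satisfies \eqref{gr}},\ \xi_k=\xi\,]\le e^{CL}\,w(\xi)/Z_K .
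\]
\end{lemma}

\begin{proof}
Write $A=A_k$. For a plaquette $p$ at distance more than $2$ from $\partial A$, let $p^*=p+e$ if $p$ lies inside $A$, and $p^*=p$ otherwise. Then $p\in\Gamma$ if and only if $p^*\in\partial\phi_k$.

The plaquettes of $\partial\phi_k$ which are not of this form lie within a bounded distance of both $\partial A$ and $\Gamma$. There are at most $C_0\Sigma(\partial A)$ of them, and the same bound holds for the plaquettes of $\Gamma$ near $\partial A$. For the other $p\in\Gamma$, the set $\partial\phi_k$ around $p^*$ is a translate of $\Gamma$ around $p$, up to distance ${\rm dist}(p,\partial A)-C_0$. By \eqref{ce},
\[
|\log Z(\phi_k)-\log Z(\phi)|\le C\,\Sigma(\partial A)\le CL .
\]

By \eqref{prof}, each $\phi$ such that $\xi=\phi_k\oplus\mc S$ for some allowed family $\mc S$ contributes at most
\[
\frac{Z(\phi)}{Z_K}\,\frac{w(\xi)}{Z(\phi_k)}\le e^{CL}\,\frac{w(\xi)}{Z_K}
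\]
to the probability. It remains to show that there are at most $e^{CL}$ such $\phi$.

Specify $A$, and one plaquette in each component of $\Gamma$. There are at most $C\sqrt L$ components, so this amounts to $e^{o(L)}$ choices. Explore $\Gamma$ from these plaquettes: examine in a fixed order each plaquette $q$ which touches a plaquette $p$ already found, and decide whether $q\in\Gamma$.

If $q$ is within distance $5$ of $\partial A$, we record the answer. This happens at most $C_0\Sigma(\partial A)\le CL$ times. Otherwise $q^*$ touches $p^*\in\partial\phi_k$, so $q^*$ does not belong to a contour of $\mc S$. Then $q\in\Gamma$ if and only if $q^*\in\partial\xi$, and the answer is read from $\xi$. Thus $\Gamma$ is determined by $\xi$ and $CL$ bits. Finally, $\Gamma$ determines $\phi$ up to a global flip.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transl}]
We first couple $\mf g_\psi$ and $\mf g_{\psi'}$, for arbitrary $\psi,\psi'\in\Omega_L$. Sample the corresponding families $\mc S,\mc S'$ independently, and let $Y$ be the symmetric difference of $\partial\psi$ and $\partial\psi'$. The contours of a bunch which does not touch $Y$ are allowed for both $\psi$ and $\psi'$. Exchanging all these bunches therefore preserves the law of the pair. So the family $\mc S''$, equal to $\mc S'$ on the bunches which touch $Y$ and to $\mc S$ on the others, has the law of $\mc S'$.

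The Peierls bound holds for $\mc S$ and $\mc S'$. By Lemma \ref{bunch}, with overwhelming probability $\psi\oplus\mc S$ and $\psi'\oplus\mc S''$ differ in at most
\begin{equation}\label{ham}
|\{\psi\ne\psi'\}|+C_0\min\{\ell^{3/2}|Y|,\ |Y|+L\}
\end{equation}
sites.

Let $\phi=\bar\eta$. By Lemma \ref{growth} we may assume that it satisfies \eqref{gr}. For $(\psi,\psi')=(\phi,\phi_k)$, the bound \eqref{ham} is at most $C_0(|\Gamma|+L)\le CL^2$. By the second assertion of Lemma \ref{bulk}, $|N(\xi_k)-K|\le CL^2$ with overwhelming probability. For $(\psi,\psi')=(\phi_k,\phi_{k+1})$, the bound \eqref{ham} is at most $C_0\ell^5\le\sqrt L$.

By Lemma \ref{shear}, Lemma \ref{step} applies to this last coupling. Summing over $k$, we obtain
\[
E_{\mu_K}\|\bar G(\bar\eta)-\bar G(\tau_e\bar\eta)\|\le e^{CL}\,\mc D(G)^{1/2}+\epsilon_L .
\]
The profile of $\tau_e\eta$ is $\tau_e\bar\eta$, and $\mu_K$ is translation invariant. Lemma \ref{bulk} thus bounds the expectations of both $\|G(\eta)-\bar G(\bar\eta)\|$ and $\|G(\tau_e\eta)-\bar G(\tau_e\bar\eta)\|$. Add the three estimates.
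\end{proof}

\subsection{Proof of the upper bounds}
Let $p_u(\eta,\xi)=P_u(\eta,\xi)/\mu_K(\xi)$, which is symmetric. Let $G_u(\eta)=\sqrt{p_u(\eta,\cdot)}$, a unit vector of $L^2(\mu_K)$.

The relative entropy of $P_u(\xi,\cdot)$ with respect to $\mu_K$ decreases at a rate at least $4\mc D(\sqrt{p_u(\xi,\cdot)})$. Its initial value, averaged over $\xi\sim\mu_K$, is at most $L^3$. By the symmetry of $p_u$, we get $\int_0^\infty\mc D(G_u)\,du\le L^3$. Given $t$, choose $u\le t$ with $\mc D(G_u)\le L^3/t$.

The total variation distance does not increase with time, and it is bounded by the Hellinger distance. By Proposition \ref{transl},
\[
E_{\mu_K}\|P_t(\eta,\cdot)-P_t(\tau_e\eta,\cdot)\|_{\TV}\le E_{\mu_K}\|G_u(\eta)-G_u(\tau_e\eta)\|\le e^{CL}\sqrt{L^3/t}+\epsilon_L .
\]
The right-hand side is $\epsilon_L$ for $t\ge e^{C'L}$, if $C'$ is large. There are $L^3$ translations, and each is a product of at most $2L$ unit translations. This proves \eqref{long} and completes the proof of Theorem \ref{t1}.

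The measure $P_t(\tau_y\eta,\cdot)$ is the translate of $P_t(\eta,\cdot)$. By \eqref{long}, the law of $\eta_t$ given $\eta_0$ is close in total variation to its own average over translations. Under this average, the corner of the hull, when the hull exists, is uniform. Since $\mb P[\eta_t\in\mc E]\to1$, the last assertion of Theorem \ref{t2} follows. It implies that at time $e^{CL}$ the process has a hull different from the initial one, with probability tending to $1$. This completes the proof of Theorem \ref{t2}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{long}, $\mb E[\eta_t(0)\mid\eta_0]-K/L^3\to0$ in mean, uniformly in $t\ge e^{CL}$. This gives the second limit.

For the first, let $\tilde\eta(k)=L^{-3}\sum_x\eta(x)e^{2\pi ik\cdot x/L}$. By translation invariance,
\[
\mf C(t)=\sum_{k\ne0}\mb E\big[\tilde\eta_0(k)\,\overline{\tilde\eta_t(k)}\big],
\]
and each term is nonnegative by reversibility. For $t\le e^{cL}$, the crystals of $\eta_0$ and $\eta_t$ coincide up to $o(L)$, by Theorem \ref{t2}. By (W), for each fixed $k$ the corresponding term converges to the squared modulus of the $k$-th Fourier coefficient of $\rho_\beta+(1-2\rho_\beta)\mb 1_{W_\rho}$. This function has variance $(\rho-\rho_\beta)(1-\rho_\beta-\rho)$. Conclude by Parseval's identity.
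\end{proof}

\section{General results}\label{general}

Consider a countable family of objects. Each object $O$ has a size $|O|\in\{1,2,\dots\}$ and a support in $\bb Z^2$ or $\bb Z^3$. Assume that at most $C_0^k$ objects of size $k$ have a given site in their support. Let $\mc O$ be a random set of objects such that, for distinct $O_1,\dots,O_j$,
\[
P[O_1,\dots,O_j\in\mc O]\le\prod_ie^{-J'|O_i|}.
\]

\begin{lemma}\label{animals}
Let $\alpha\in\{1/2,2/3\}$ and $q=1/\alpha$. Suppose that $J'$ is larger than an absolute constant, and fix a site $x$ and $n\ge1$. With probability at least $1-C_0e^{-n^\alpha}$, every connected set $X\ni x$ with $|X|\le n$ satisfies $\sum|O|^q<\delta n/2$, where the sum runs over the objects of $\mc O$ whose support meets $X$.
\end{lemma}

\begin{proof}
The probability that an object of $\mc O$ of size larger than $n^\alpha$ meets $B_n(x)$ is at most $(2n+1)^3\sum_{k>n^\alpha}(C_0e^{-J'})^k\le C_0e^{-n^\alpha}$. Discard this event.

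For $u\in\{1,2,4,\dots\}$ with $u\le n^\alpha$, let $T_u(X)$ be the total size of the objects of $\mc O$ which meet $X$ and have size in $[u,2u)$. Put $b_u=(\delta/24)(n/u^2+n^\alpha)$. If $T_u(X)\le b_u$ for all $u$, then
\[
\sum|O|^q\le\sum_u(2u)^{q-1}b_u\le\frac{\delta n}{12}\Big(2+\frac1{1-2^{-1/2}}\Big)<\frac{\delta n}2\,.
\]

Fix $u$ and tile the lattice by cubes of side $u^2$. The set $X$ is the range of a walk of at most $2n$ steps starting from $x$. Record the tile which the walk occupies every $u^2$ steps. With $m=1+\lfloor2n/u^2\rfloor$, we see that $X$ is contained in one of at most $27^m$ deterministic sets $Y$, each with $|Y|\le27mu^6$. For such a set,
\[
P[T_u(Y)>b_u]\le e^{-J'b_u/2}\exp\Big\{|Y|\sum_{k\ge u}(C_0e^{-J'/2})^k\Big\}\le e^{-J'b_u/2+m}
\]
when $J'$ is large. The union over $Y$ has probability at most $e^{5m-J'b_u/2}\le e^{5-2n^\alpha}$, again for large $J'$. Sum over the at most $1+\log_2n$ values of $u$.
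\end{proof}

The last lemma concerns the bunches defined in Section \ref{move}.

\begin{lemma}\label{bunch}
Let $\mc S,\mc S'$ be random families of small contours in $\Lambda_L$, such that the contours within each family do not touch. Assume that, for all families $\mc T,\mc T'$,
\[
P[\mc T\subset\mc S,\ \mc T'\subset\mc S']\le2L^3\prod_{\gamma\in\mc T}e^{-(J-1)|\gamma|}\prod_{\gamma\in\mc T'}e^{-(J-1)|\gamma|}.
\]
Fix a set $Y$ of plaquettes. With overwhelming probability, uniformly in $Y$, every bunch has at most $\ell$ plaquettes and $\sum|O|^3\le|Y|+L$, where the sum runs over the bunches which touch $Y$.
\end{lemma}

\begin{proof}
The contours which form a bunch are determined by stating, for each of its plaquettes, whether it belongs to $\mc S$, to $\mc S'$ or to both. Hence distinct connected sets $O_1,\dots,O_j$ are all bunches with probability at most $2L^3\prod_ip(O_i)$, where $p(O)=(3e^{1-J})^{|O|}$. At most $C_0^k$ connected sets of $k$ plaquettes touch a given plaquette. The first assertion follows from a union bound.

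Let $T$ be the sum of $|O|^3$ over the bunches which touch $Y$ and have at most $\ell$ plaquettes. For $|O|\le\ell$ we have
\[
a(O):=e^{|O|^3/\ell^2}-1\le\ell^{-2}|O|^3e^{|O|}.
\]
Expanding the product of the factors $1+a(O)$ over these bunches gives, for large $J$,
\[
E\big[e^{T/\ell^2}\big]\le2L^3\exp\Big\{\sum_{O\text{ touching }Y,\ |O|\le\ell}a(O)\,p(O)\Big\}\le2L^3e^{|Y|/\ell^2}.
\]
Therefore $P[T>|Y|+L]\le2L^3e^{-L/\ell^2}$.
\end{proof}

\end{document}
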